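\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BP}{\mathbb P}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}
\newcommand{\CU}{\mathcal U}
\newcommand{\Mb}{\overline{M}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\mult}{mult}

\title[Connectedness of $\Mb_{g,n}(X,e)$]{Connectedness of the Moduli Spaces of Curves of Every Genus on Cubic Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

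\begin{document}

\begin{abstract}
We prove that the Kontsevich space $\Mb_{g,n}(X,e)$ of a smooth cubic threefold $X$ is connected for every genus and every degree, although the number of its irreducible components is unbounded. The same holds for quartic double solids and for del Pezzo threefolds of degree four and five. The proof rests on a form of Bend-and-Break that needs no relation between the genus and the degree. By a related argument, every curve on a Fano threefold with very ample anticanonical class deforms, as an effective cycle, to a sum of rational curves of anticanonical degree at most four.
\end{abstract}

\maketitle

\section{Introduction}

The genus and the class of a stable map to a smooth complex projective variety $X$ do not change under deformation. A basic question about the Kontsevich spaces of $X$ is whether these are the only such invariants. When $X$ is a point this is the connectedness of $\Mb_{g,n}$, and for $X=G/P$ it is a theorem of Kim and Pandharipande \cite{KP01}. For a cubic threefold, the irreducible components are known in genus zero \cite{Sta00}, and the main components are known in genus one \cite{Fen25}. We answer the question in all genera.

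In this paper, a \emph{del Pezzo threefold} is a smooth Fano threefold with $\Pic(X)=\BZ H$ and $-K_X=2H$. Its degree is $H^3$. In degrees $2,3,4,5$ these are the quartic double solids, the cubic threefolds, the intersections of two quadrics, and the linear section of $\mathrm{Gr}(2,5)$. We write $\Mb_{g,n}(X,e)$ for the space of stable maps of $H$-degree $e$.

\begin{theorem}\label{main}
Let $X$ be a smooth cubic threefold, or any del Pezzo threefold of degree at least $2$. Then $\Mb_{g,n}(X,e)$ is connected for all $g,n\geqslant 0$ and all $e\geqslant 1$.
\end{theorem}

Equivalently, every stable map to $X$ deforms, in a connected family, to a map onto a line. For Fano threefolds of arbitrary index, such as quartic threefolds, we prove a statement about cycles. It is an integral form of the cone theorem, in which the decomposition into rational curves comes from a deformation.

\begin{theorem}\label{cycles}
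Let $X$ be a smooth Fano threefold with $-K_X$ very ample. Every connected component of the Chow variety of effective $1$-cycles on $X$ contains a sum of rational curves of anticanonical degree at most $4$.
\end{theorem}

Theorem \ref{main} follows by induction from the next result. A \emph{ghost} of a stable map is a connected contracted subcurve of positive arithmetic genus. A \emph{leaf} is a non-contracted component isomorphic to $\BP^1$ that meets the rest of the domain in exactly one point.

\begin{theorem}[Bend-and-Break in arbitrary genus]\label{BB}
Let $X$ be a del Pezzo threefold of degree at least $2$. If $e\geqslant1$ and $(g,e)\neq(0,1)$, then every connected component of $\Mb_{g,0}(X,e)$ contains a map with a ghost or a leaf.
\end{theorem}

\subsection{Geometric Manin's Conjecture}
The uniqueness part of Geometric Manin's Conjecture \cite{LT19,LRT25} predicts that a cubic threefold carries a single well-behaved family of curves of given genus and degree, provided that the degree is large compared with the genus. Without this proviso, even the smooth embedded curves form many families.

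\begin{example}
Let $S$ be a smooth hyperplane section of a cubic threefold $X$, and fix $N>0$. For $\delta\in K_S^\perp\subset\Pic(S)$ with $\delta^2=-N$ and for $m\gg0$, a general $C\in|mH+\delta|$ is a smooth curve whose degree $e$ and genus $g$ depend only on $m$ and $N$. Since $h^0(C,\CO_C(1))=4$, every small deformation of $C$ lies in a unique hyperplane. Hence different Weyl group orbits of $\delta$ give disjoint open subsets of $\Mb_{g,0}(X,e)$. The number of orbits is unbounded as $N$ varies.
\end{example}

Theorem \ref{main} is a uniqueness statement that survives for all $(g,e)$: all these families, together with the multiple covers and the components with reducible general member, lie in one connected space.

\subsection{Results and strategies}
On a threefold, the expected dimension $-K_X\cdot C$ does not depend on the genus. The difficulty is that a degenerate curve may have far more than $-K_X\cdot C$ nodes. Its components then cannot be moved separately, so one cannot simply iterate a breaking argument. We instead assume that a connected component $Z$ has no ghosts and no leaves, and reach a contradiction in two stages.

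\subsubsection{\textbf{Moving into a hyperplane section}}
Fix a smooth $S\in|H|$. We choose a member of $Z$ that is as degenerate as possible along $S$, and we deform it while preserving only its behavior along $S$. The resulting family is complete. Since $X\setminus S$ is affine, a member is determined up to finitely many choices by the points where it meets $S$. Since $-K_X=2S$, there are enough deformations to move all these points. It follows that the part of the curve outside $S$ is a union of lines, and then that it is empty.

\subsubsection{\textbf{Curves on the hyperplane section}}
On a surface, intersection points persist under deformation, so components can be moved separately. We move as much of the curve as possible onto a cuspidal anticanonical curve, and then bring all points of attachment to the cusp. This produces a leaf.

\subsection{Comparison to homogeneous targets}
The proof in \cite{KP01} degenerates a map by a torus action, which carries all its nodes along at once. Del Pezzo threefolds of degree at most $4$ have finite automorphism group, and the extremal choice above takes the place of the limit under the torus. This uses the index in an essential way. We do not know whether Theorem \ref{main} holds for Fano threefolds of Picard rank one and index one. We also leave aside del Pezzo threefolds of degree one, where $|H|$ has a base point.

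\subsection{Previous works}
Rational curves on del Pezzo threefolds are classified in \cite{Sta00,CS09,LT19}, and Movable Bend-and-Break for rational curves on Fano threefolds is proved in \cite{BLRT22}. Feng \cite{Fen25} treats genus one curves on cubic threefolds, and Feng and Okamura \cite{FO26} treat degrees four and five. Curves of arbitrary genus and comparatively large degree are studied in \cite{LRT25,Has24,JLR26}. Koll\'ar and Tian \cite{KT23} show that algebraically equivalent curves on any smooth projective variety become deformation equivalent after a common auxiliary curve is attached. Theorem \ref{main} says that on our threefolds, connected curves of the same genus need no auxiliary curve. Tian and Zong \cite{TZ14} show that rational curves generate the Chow group of $1$-cycles of a rationally connected variety; there the coefficients may be negative, unlike in Theorem \ref{cycles}.

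Three ideas below are borrowed. Specializing a curve into a hyperplane while recording contact orders goes back to Caporaso--Harris \cite{CH98} and Vakil \cite{Vak00}. Bounding a complete family through its behavior over a fixed divisor is the method of Diaz \cite{Dia84}. The compactification by finite maps is due to Alexeev and Knutson \cite{AK10}.

\medskip
\noindent\textbf{Leitfaden:} Section \ref{prelim} sets up the deformation theory and collects facts on del Pezzo threefolds. Sections \ref{three} and \ref{surf} carry out the two stages above. Section \ref{proofs} proves the main theorems. The proof of Theorem \ref{cycles} can be read independently of the rest.

\section{Preliminaries}\label{prelim}

We work over $\BC$. Varieties are irreducible, and $Y$ denotes a smooth projective variety. We will use the following standard fact.

\begin{lemma}\label{ample}
Let $u:W\to Y$ be a morphism from a projective variety with $\dim u(W)\geqslant2$. Then the preimage of any effective ample divisor is connected.
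\end{lemma}

\subsection{Deformation theory of branchcurves}\hfill

\smallskip\noindent
A \emph{branchcurve} in $Y$ is a finite morphism $b:B\to Y$, where $B$ is a reduced projective curve, possibly disconnected. Families of branchcurves are flat by definition.

\begin{theorem}\cite[Theorem 0.4]{AK10}\label{AK}
Branchcurves in $Y$ with fixed degree and fixed $\chi(\CO_B)$ form a proper algebraic stack with finite stabilizers.
\end{theorem}

The same then holds with marked points, which may coincide or be singular. Given a family of pointed branchcurves over a variety, the closure of its image in the stack is the image of a generically finite morphism from a smooth projective variety $T$. We call the family over $T$ a \emph{completion}.

A reduced curve is \emph{seminormal} if each singular point is analytically a union of coordinate axes. Such a curve is determined by its normalization and the sets of points that are identified. If $f:C\to Y$ is a non-constant stable map of genus $g$, its Stein factorization $B\to Y$ is a connected seminormal branchcurve. We have
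\begin{equation}\label{genus}
p_a(B)\leqslant g,\quad\text{with equality if and only if $f$ has no ghost.}
\end{equation}
Conversely, let $B$ be a connected seminormal branchcurve. A \emph{lift} of $B$ is a stable map obtained by replacing each point with $r\geqslant3$ branches by a contracted stable $r$-pointed curve of genus zero. The lifts are exactly the stable maps without ghosts whose Stein factorization is $B$. They form a connected family. If they lie in a connected component $Z$ of $\Mb_{g,0}(Y,\beta)$, we write $B\in Z$. We call $Z$ \emph{ghost-free} if none of its members has a ghost.

\begin{lemma}\label{family}
Let $\CB\to T$ be a family of connected branchcurves over a smooth connected curve, and suppose that some fibre $B_0$ is seminormal. Then a general fibre is seminormal. If $B_0\in Z$ and $Z$ is ghost-free, then every fibre $B_t$ is seminormal and $B_t\in Z$.
\end{lemma}

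\begin{proof}
Let $g=p_a(B_0)$. After a finite base change, there is a family of stable maps $\CC\to T$ whose general fibre is a lift of the seminormalization of $B_t$. Its genus $g'$ is at most $g$, with equality exactly when a general $B_t$ is seminormal.

Let $\CC\to\CB'\to Y\times T$ be the Stein factorization. Over a dense open subset of $T$ there is a finite bijective birational morphism $\CB'\to\CB$. The fibres of $\CC$ are reduced, so a function that is regular off a fibre and integral over $\CO_{Y\times T}$ is regular. Hence $\CB'\to\CB$ extends over $T$. It is an isomorphism over the normal locus of $\CB$, so it is bijective outside finitely many points. The surface $\CB$ is Cohen--Macaulay, so its punctured neighborhoods are connected \cite{Har62}. Therefore $\CB'\to\CB$ is bijective everywhere.

It follows that for every $t$ the Stein factorization of $C_t$ is the seminormalization of $B_t$. At $t=0$, \eqref{genus} gives $g\leqslant g'$. Thus $g'=g$ and $C_0$ is a lift of $B_0$. If $B_0\in Z$, then every $C_t$ lies in $Z$. If moreover $Z$ is ghost-free, \eqref{genus} shows that the seminormalization of $B_t$ has genus $g$, so it equals $B_t$.
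\end{proof}

\begin{lemma}\label{dim}
At a seminormal branchcurve $b:B\to Y$, every irreducible component of the stack of branchcurves has dimension at least
\[
-K_Y\cdot b_*B+(\dim Y-3)\chi(\CO_B).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{family}, all small deformations of $B$ are seminormal. Seminormal curves are smoothable, so the stack of curves has pure dimension $-3\chi(\CO_B)$ near $B$. By \cite[I.2.17 and II.1.7]{Kol96}, every component of the relative space of morphisms through $b$ has dimension at least $-3\chi(\CO_B)+\chi(b^*T_Y)$.
\end{proof}

The next lemma lets us cut a curve apart, deform the pieces, and return to $Z$.

\begin{lemma}[Gluing]\label{glue}
Let $Z$ be ghost-free. Suppose that $B\in Z$ is obtained from a seminormal branchcurve $A$ by identifying $s=\chi(\CO_A)-\chi(\CO_B)$ pairs of points $(x_i,x_i')$. Let $\CA\to T$ be a family of branchcurves over a projective variety, with $A_0=A$. Assume that each pair extends to a pair of sections with the same image in $Y$. Then for every $t\in T$ there exist $B_t\in Z$ and a finite birational $Y$-morphism $A_t\to B_t$, which is an isomorphism away from the images in $Y$ of the points $x_i(t)$.
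\end{lemma}

\begin{proof}
We may assume that $T$ is a smooth connected curve through $0$ and $t$. Regard $\CO_\CA$ as an algebra on $Y\times T$, and consider the map
\[
\CO_\CA\to\CO_T^{\oplus s},\qquad u\mapsto\big(u(x_i)-u(x_i'))_i.
\]
Its kernel is a subalgebra, and its image is torsion-free over $T$. Hence the kernel is flat over $T$, and its fibres are subalgebras of the $\CO_{A_t}$. It therefore defines a family of branchcurves $B_t$. By the value of $s$, the map is surjective at $t=0$, so $B_0=B$. Now apply Lemma \ref{family}.
\end{proof}

\subsection{Components without ghosts and leaves}

\begin{definition}
A connected component of $\Mb_{g,0}(Y,\beta)$, with $\beta\neq0$, is \emph{bare} if none of its members has a ghost or a leaf.
\end{definition}

\begin{lemma}\label{bare}
Let $Z$ be bare and $B\in Z$. Let $D\subset Y$ be a rational curve with normalization $\BP^1\to D$.
\begin{enumerate}
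\item No component of $B$ isomorphic to $\BP^1$ meets the rest of $B$ in exactly one point.
\item Every component of $B$ with image $D$ is birational to $D$.
\item Two branches of $B$ that map to $D$ and lie over the same point of $\BP^1$ do not meet.
\end{enumerate}
\end{lemma}

\begin{proof}
A component as in (1) would be a leaf of any lift of $B$.

If (2) fails, let $C_1$ be the normalization of the offending component, and choose any lift $C$ of $B$. If (2) holds and (3) fails, the two branches lie on distinct components. Choose a lift $C$ in which they are joined by a node, or through a contracted component with three nodes. Let $C_1$ be the genus zero curve formed by the normalizations of the two components, joined in this way.

In both cases we have a map $\phi:C_1\to\BP^1$ of degree $m\geqslant2$. Let $h$ be the genus of $C_1$. Mark the points $c_1,\dots,c_n\in C_1$ over the remaining nodes of $C$, and put $y_i=\phi(c_i)$. Let $\Phi$ be the fibre over $(y_i)$ of
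\[
ev:\Mb_{h,n}(\BP^1,m)\to(\BP^1)^n.
\]
Regluing the marked points gives a morphism $\Phi\to\Mb_{g,0}(Y,\beta)$ that sends $\phi$ to $C$. It suffices to deform $\phi$ in $\Phi$ to a map with a ghost or with an unmarked leaf.

Suppose $h=0$. Then $\Mb_{0,n}(\BP^1,m)$ is irreducible and normal. The map $ev$ has a rational section: take the identity of $\BP^1$ with the prescribed marked points, and attach a fixed leaf of degree $m-1$. So the finite part of the Stein factorization of $ev$ is an isomorphism, and $\Phi$ is connected. It contains a map with an unmarked leaf, obtained by attaching one to any pointed map of degree one.

Suppose $h>0$. Choose a coordinate in which $\infty$ is not a branch point of $\phi$. The equations $\lambda\phi(c_i')=y_i$ define a curve that is finite and flat over $\{\lambda\in\BC^*\}$. Follow a component of it through $(1,(c_i))$, and let $\lambda$ tend to $0$. The limit in $\Phi$ contracts $C_1$, so it has a ghost.
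\end{proof}

\subsection{Del Pezzo threefolds}\hfill

\smallskip\noindent
From now until Section \ref{anyindex}, $X$ is a del Pezzo threefold of degree $d\geqslant2$. Then $d\leqslant5$, and a smooth $S\in|H|$ is a del Pezzo surface of degree $d$. If $d\geqslant3$, then $H$ is very ample. If $d=2$, then $|H|$ defines a double cover of $\BP^3$ branched over a smooth quartic surface \cite{IP99}. A \emph{line} is a curve of $H$-degree one.

\begin{lemma}\label{cone}
A non-constant family of lines through a point $z\in X$, parametrized by a smooth projective curve $T$, contains every line through $z$.
\end{lemma}

\begin{proof}
Let $P\to T$ be the ruled surface and $\sigma$ the section mapping to $z$. Let $\Sigma\in|aH|$ be the image of $P$, and let $\delta$ be the degree of $u:P\to\Sigma$. The ideal of $z$ pulls back to $\CO_P(-\sigma)$. The class $u^*H-\sigma$ is numerically a multiple of a fibre, and $u^*H\cdot\sigma=0$. Hence
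\[
\delta\cdot\mult_z\Sigma=-\sigma^2=(u^*H)^2=\delta ad.
\]
A line $L$ through $z$ satisfies $\Sigma\cdot L=a<\mult_z\Sigma$, so it lies in $\Sigma$. Take an irreducible curve in $P$ that maps onto $L$. If it were not a fibre, a general member of the family would meet $L$ in a second point. It would then have the same image as $L$ under the finite morphism defined by $|H|$, which is impossible.
\end{proof}

The next lemma is the $a$-invariant computation of \cite[Lemma 7.2]{LT19}. We include the short proof.

\begin{lemma}\label{dominant}
Every irreducible component of $\Mor(\BP^1,X)$ of positive degree sweeps out $X$.
\end{lemma}

\begin{proof}
A component of degree $e$ has dimension at least $2e+3$, whereas maps onto a fixed curve depend on at most $2e+1$ parameters. Suppose that it sweeps out a surface, with resolution $\Sigma$. A general member $C$ is free on $\Sigma$, so $-K_\Sigma\cdot C+2\geqslant2e+3$. Thus $h^0(K_\Sigma+tH)=0$ for $t=0,1,2$. Kawamata--Viehweg vanishing gives $\chi(K_\Sigma+tH)=\frac12H^2(t-1)(t-2)$, where $H^2$ is computed on $\Sigma$. Setting $t=0$ gives $H^2=\chi(\CO_\Sigma)\leqslant1$. But $H^2$ is a positive multiple of $d$.
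\end{proof}

\begin{lemma}\label{lines}
The space of lines $\Mb_{0,0}(X,1)$ is connected.
\end{lemma}

\begin{proof}
This is classical; here is a uniform argument. Let $V$ be an irreducible component, and let $S\in|H|$ be smooth. The lines of $V$ cover $X$ by Lemma \ref{dominant}. Suppose that none of them lies in $S$. Then those meeting a smooth fibre $Q$ of a conic bundle on $S$ sweep out a surface that meets $S$ only along $Q$. This is impossible, since every surface in $X$ is ample and $Q$ is not ample on $S$. So $V$ contains a line of every smooth $S$, and hence a full monodromy orbit of lines of $S$.

The vanishing cycles of a Lefschetz pencil generate the root lattice $K_S^\perp$. The monodromy group is therefore the full Weyl group, which is transitive on lines. Thus every $V$ contains all lines of $S$.
\end{proof}

\begin{lemma}\label{cusp}
Some smooth $S\in|H|$ contains an integral cuspidal curve $E\in|-K_S|$.
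\end{lemma}

\begin{proof}
A line on a smooth cubic surface contains only finitely many parabolic points. Hence some point of the parabolic curve lies on no line, and the tangent plane there cuts out a cuspidal cubic. For $d=4,5$, blow up general points of $S$ to obtain a cubic surface, and push this curve forward.

For $d=2$, the branch quartic is not ruled. By the Monge--Salmon--Cayley theorem, an asymptotic line at a general point has contact exactly three. Let $E$ be the preimage of this line, and $S$ the preimage of a general plane containing it.
\end{proof}

\section{Moving into a hyperplane section}\label{three}

\begin{prop}\label{push}
Let $Z\subset\Mb_{g,0}(X,e)$ be a bare component with $(g,e)\neq(0,1)$, and let $S\in|H|$ be smooth. Then some member of $Z$ has image in $S$.
\end{prop}

\begin{proof}
For $B\in Z$, let $B_S$ be the union of the components that map into $S$, and let $B'$ be the union of the others. Let $A$ be the curve obtained by normalizing $B'$ at its points over $S$, and let $r$ be the number of points of $A$ over $S$. Put
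\[
\kappa(B)=r-2\chi(\CO_A)\geqslant-2e.
\]
Choose $B$ so that $\deg B_S$ is maximal and, subject to this, $\kappa(B)$ is minimal. We assume that $e'=\deg A$ is positive and derive a contradiction.

\smallskip\noindent\textbf{Step 1. A large family.}
Let $\sum_{i=1}^rm_ip_i$ be the pullback of $S$ to $A$, so that $\sum m_i=e'$. Let $w_1,\dots,w_\ell$ be the points of $B'$ over $S$, and let $w_{j(i)}$ be the image of $p_i$. Put $P_j=B_S$ if $w_j\in B_S$, and $P_j=S$ otherwise. Each $P_j$ has pure positive dimension and is finite over $S$. Let $P=\prod_jP_j$.

Consider the deformations of $(A\to X,p_1,\dots,p_r)$, together with a point $y=(y_j)\in P$, subject to two conditions:
\begin{itemize}
\item the pullback of $S$ is $\sum m_ip_i$;
\item $p_i$ and $y_{j(i)}$ have the same image in $S$.
\end{itemize}
The curve $B$ gives one such object. By Lemma \ref{dim}, there are at least $2e'+r+\dim P$ parameters. Locally, the first condition is given by $e'$ equations, and the second by $2r$ further equations. Take an irreducible component through our object and complete it. We obtain a family $\CA\to T$ over a smooth projective variety, with sections $p_i$ and a morphism $y:T\to P$. The map from $T$ to the moduli of these data is generically finite, and
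\begin{equation}\label{lower}
\dim T\geqslant\dim P+(e'-r).
\end{equation}
After a further generically finite base change, we may assume that the irreducible components of $\CA$ have irreducible general fibres, and that the singular points of a general fibre are given by sections.

Apply Lemma \ref{glue} to the family $B_S\sqcup A_t$. For each $t\in T$ we obtain $B_t\in Z$ and a finite birational morphism $B_S\sqcup A_t\to B_t$, which is an isomorphism over $X\setminus S$.

\smallskip\noindent\textbf{Step 2. The family does not degenerate along $S$.}
By the maximality of $\deg B_S$, no component of any $A_t$ maps into $S$. The pullback of $S$ to $\CA$ is therefore finite and flat over $T$, so it is supported on the sections $p_i$.

Suppose that $A_t$ has $s\leqslant r$ points over $S$, with $\rho_1,\dots,\rho_s$ branches and delta invariants $\delta_1,\dots,\delta_s$. Since $\rho_a\leqslant\delta_a+1$,
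\[
\kappa(B_t)=\sum\rho_a-2\chi(\CO_A)-2\sum\delta_a\leqslant\kappa(B)-(r-s)-\sum\delta_a.
\]
By minimality, $s=r$ and all $\delta_a$ vanish. So the sections $p_i$ are disjoint and lie in the smooth locus of $\CA\to T$. In particular, every $A_t$ is seminormal.

A section through a singular point of the general fibre stays in the singular locus of the fibres. It thus maps $T$ into the affine variety $X\setminus S$, and its image in $X$ is a point.

\smallskip\noindent\textbf{Step 3. The morphism $y$ is generically finite.}
Otherwise, let $T'$ be the normalization of a complete curve through a general point of $T$ on which $y$ is constant. The image of $\CA_{T'}$ in $X$ meets the ample divisor $S$ in a finite set, so it is a curve. Each component of the normalization of $\CA_{T'}$ is then a finite cover of $D\times T'$, where $D$ is the normalization of a component of this curve.

Pick $x\in D$ over $S$. The preimage of $\{x\}\times T'$ is a union of some of the sections $p_i$. By Step 2, near these sections the cover has the analytic form $(u,t)\mapsto(u^k,t)$. Hence no other component of the branch curve meets $\{x\}\times T'$. Such a component cannot dominate $D$, so it has the form $\{x'\}\times T'$.

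Thus, for general $t\in T'$, the normalization of $A_t$ covers a fixed curve with fixed degree and fixed branch points. The marked points and the singular points of $A_t$ lie over fixed points of $X$. This leaves finitely many possibilities for the pointed seminormal branchcurve $A_t$. That is a contradiction, since $T$ is generically finite over moduli.

Comparing with \eqref{lower}, we find that $e'=r$, so all $m_i$ equal $1$. We also find that $T$ surjects onto an irreducible component of $P$. In particular, the image of each $p_i$ in $S$ moves.

\smallskip\noindent\textbf{Step 4. Every $A_t$ is a union of lines.}
Let $\CR$ be an irreducible component of $\CA$. Since $\CA$ is smooth along the $p_i$, the preimage of $S$ in $\CR$ is a disjoint union of some of these sections. It is non-empty because $S$ is ample. By Step 3, the image of $\CR$ in $X$ has dimension at least two. Lemma \ref{ample} now shows that $\CR$ contains exactly one section.

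We may therefore write $\CA=\CR_1\cup\dots\cup\CR_r$ with $p_i\subset\CR_i$. For every $t$, the reduced fibre $R_i(t)$ of $\CR_i$ has degree one. It maps isomorphically onto a line $L_i(t)$.

\smallskip\noindent\textbf{Step 5. Conclusion.}
Suppose that, for general $t$, $R_1(t)$ meets no other component of $A_t$. Then its image in $B_t$ meets the rest of $B_t$ in at most one point. Since $B_t$ is connected and is not a line, this contradicts Lemma \ref{bare}(1).

So we may assume that $\CR_1\cap\CR_2$ contains a section $\sigma$. By Step 2, $\sigma$ maps to a point $z\notin S$. Lemma \ref{bare}(3) gives
\begin{equation}\label{distinct}
L_1(t)\neq L_2(t)\quad\text{for all }t\in T.
\end{equation}

Assume $j(1)\neq j(2)$. By Step 3, there is a complete curve in $T$ on which $y_{j(1)}$ moves and $y_{j(2)}$ is constant. Along it, $L_1(t)$ moves. The line $L_2(t)$ is constant, because a surface cannot meet $S$ in a single point. Lemma \ref{cone} now contradicts \eqref{distinct}.

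Assume $j(1)=j(2)$. Then $L_1(t)$ and $L_2(t)$ share both $z$ and a point $q(t)\in S$. By \eqref{distinct}, $d=2$ and the covering involution exchanges the two lines. Let $G\in|2H|$ be the ramification divisor. The line $L_1(t)$ is not contained in $G$. Its common points with its conjugate are fixed by the involution, so $L_1(t)\cap G=\{z,q(t)\}$. The preimage of $G$ in $\CR_1$ is then the disconnected set $\sigma\sqcup p_1$. This contradicts Lemma \ref{ample}.
\end{proof}

\section{Curves on the hyperplane section}\label{surf}

Let $S$ and $E$ be as in Lemma \ref{cusp}, and let $c$ be the cusp of $E$. The degree of a curve on $S$ is its intersection number with $E$.

\begin{lemma}\label{linear}
Let $D$ be a divisor of degree $m\geqslant1$ on $S$, and let $V\subset|D|$ be a closed subvariety none of whose members contains $E$. Then $\dim V\leqslant m-1$. If equality holds and $m\geqslant2$, some member of $V$ meets $E$ only at $c$.
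\end{lemma}

\begin{proof}
Restriction to $E$ is a linear projection $|D|\dashrightarrow|\CO_E(D)|\cong\BP^{m-1}$ whose center is disjoint from $V$. It is therefore finite on $V$, and surjective if $\dim V=m-1$. Let $m\geqslant2$. On the normalization of $E$, take the section vanishing to order $m$ at the point over $c$. It lies in the conductor, so it descends to $E$.
\end{proof}

\begin{lemma}\label{persist}
Let $\CA\to T$ be a family of branchcurves in $S$ over a variety, and let $(x,x')$ be an isolated point of $A_0\times_SA_0$. After a dominant base change by a variety with a point over $0$, the points $x$ and $x'$ extend to sections with the same image in $S$.
\end{lemma}

\begin{proof}
The scheme $\CA\times_{S\times T}\CA$ is locally defined by two equations in $\CA\times_T\CA$, which has pure dimension $\dim T+2$. An irreducible component through $(x,x')$ thus has dimension at least $\dim T$. One of its fibres has an isolated point, so it dominates $T$. Take it as the new base.
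\end{proof}

\begin{prop}\label{surface}
If $\Mb_{g,0}(S,\beta)$ has a bare component $Z$, then $g=0$ and $\beta$ has degree one.
\end{prop}

\begin{proof}
For $B\in Z$, let $B_E$ be the union of the components that map onto $E$. Call $B$ \emph{maximal} if $\deg B_E$ is as large as possible.

\smallskip\noindent\textbf{Step 1. The image of a maximal $B$ has only rational components.}
Suppose that a component $D$ of the image has degree $m$ and geometric genus $h\geqslant1$. Let $M$ be an irreducible component of the stack of branchcurves through the normalization $\widetilde D\to S$. By Lemma \ref{dim}, $\dim M\geqslant m+h-1\geqslant m$. A general member of $M$ is smooth and birational onto its image. So the image $V\subset|D|$ of $M$ has dimension at least $m$, and some member of $V$ contains $E$ by Lemma \ref{linear}.

We carry $B$ along with $\widetilde D$. Let $A$ be the normalization of $B$. \'Etale locally on $M$, extend the branch points of the components of $A$ over $\widetilde D$ to disjoint sections. These components then extend to covers of the deformed curves $\widetilde D_t$. Keep the other components of $A$ constant.

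Present $B$ by $\chi(\CO_A)-\chi(\CO_B)$ pairs of points of $A$. If the two points of a pair lie over different points of the normalization of $b(B)$, Lemma \ref{persist} applies. If they lie over the same point of $\widetilde D$, they also extend after a dominant base change, because the fibre product of the two covers over $\widetilde D_t$ is flat over the base. The remaining pairs lie on constant components and extend trivially.

Complete the family and apply Lemma \ref{glue}. If $D$ has multiplicity $k$ in $b_*B$, then for every $D'\in V$ we obtain a member of $Z$ with cycle $b_*B+k(D'-D)$. Taking $D'\supset E$ contradicts maximality.

By Lemma \ref{bare}(2) and (3), the components of a maximal $B$ are now birational onto their images, and the singular points of $B$ lie over singular points of the reduced image. Hence only finitely many maximal curves have a given cycle.

\smallskip\noindent\textbf{Step 2. The part outside $E$ has genus zero.}
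Fix a maximal $B$. Let $A_1,\dots,A_n$ be the connected components of the union of the components not in $B_E$. Let $A_i$ have degree $m_i$ and arithmetic genus $g_i$, and let $M_i$ be an irreducible component of the stack of branchcurves through $A_i$.

Each $A_i\times_SB_E$ is finite, so Lemmas \ref{persist} and \ref{glue} apply. For any choice of $A_i'\in M_i$, they show that $B_E\sqcup A_1'\sqcup\dots\sqcup A_n'$ maps finitely and birationally to a member of $Z$. This member is again maximal. So no member of $M_i$ has a component over $E$. By the finiteness in Step 1, $M_i$ is generically finite over its image $V_i$ in the corresponding linear system. Lemmas \ref{dim} and \ref{linear} give
\[
m_i+g_i-1\leqslant\dim V_i\leqslant m_i-1.
\]
Thus $g_i=0$ and $\dim V_i=m_i-1$.

\smallskip\noindent\textbf{Step 3. We have $g=0$.}
If $B_E$ is empty, then $g=g_1=0$. Suppose that it is not. If some $m_i=1$, then $A_i\cong\BP^1$ meets $B_E$ in exactly one point, contrary to Lemma \ref{bare}(1). So all $m_i\geqslant2$. By Lemma \ref{linear}, we can choose every $A_i'$ to meet $E$ only at $c$. Let $B^*\in Z$ be the resulting curve, and let $R$ be a component of $B^*$ over $E$.

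The normalization of $E$ is bijective. By Lemma \ref{bare}(2) and (3), $R\cong\BP^1$, and $R$ meets no other component over $E$. It meets the remaining components at most in its unique point over $c$. Lemma \ref{bare}(1) forces $B^*=R$, so $g=0$.

\smallskip\noindent\textbf{Step 4. The degree is one.}
A reducible stable map of genus zero has a leaf. So every member of $Z$ has domain $\BP^1$, and it is birational onto its image by Lemma \ref{bare}(2). If $\deg\beta\geqslant2$, then $\dim Z\geqslant1$. A complete curve in $Z$ gives a $\BP^1$-bundle over a curve with a surjective morphism to $S$. This is impossible, because $S$ has Picard rank $10-d>2$.
\end{proof}

\section{Proof of main theorems}\label{proofs}

\subsection{Del Pezzo threefolds}

\begin{proof}[Proof of Theorem \ref{BB}]
Suppose that $Z$ is a bare component with $(g,e)\neq(0,1)$. Choose $S$ as in Lemma \ref{cusp}. By Proposition \ref{push}, some member of $Z$ maps into $S$. Its connected component in the Kontsevich space of $S$ maps into $Z$, so it is bare. This contradicts Proposition \ref{surface}.
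\end{proof}

For the induction, we need to carry a leaf along while the rest of the curve moves.

\begin{lemma}\label{drag}
Let $W\to X$ be a surjective morphism from a projective variety.
\begin{enumerate}
\item If $T$ is a connected projective scheme over $X$, then every connected component of $T\times_XW$ surjects onto $T$.
\item $W\times_XW$ is connected.
\end{enumerate}
\end{lemma}

\begin{proof}
By Stein factorization, we may assume that $W\to X$ is finite. Since $X$ is normal, this morphism is universally open \cite[14.4.4]{EGA}. It is also proper, so (1) follows.

Let $R\subset W\times_XW$ be the connected component containing the diagonal. The triples $(w_1,w_2,w_3)$ with $(w_1,w_2)\in R$ and $(w_2,w_3)\in R$ form an open and closed subset of $R\times_XW$. By (1), each of its connected components contains a triple with $w_1=w_2$. Hence $(w_1,w_3)\in R$ for all these triples, and $R$ is an equivalence relation. Since $R$ is open and closed, and $W\to X$ is finite and open, $W/R\to X$ is a connected covering space in the analytic topology. A Fano variety is simply connected, so $R=W\times_XW$.
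\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The morphisms that forget a marked point are proper and surjective with connected fibres, so we may assume $n=0$. Let $\Lambda\subset\Mb_{g,0}(X,e)$ be the locus of maps onto lines. It is proper over the space of lines, with fibres $\Mb_{g,0}(\BP^1,e)$. So $\Lambda$ is connected by Lemma \ref{lines} and \cite{KP01}. We show by induction on $g+e$ that every connected component $Z$ meets $\Lambda$. This is clear for $(g,e)=(0,1)$. Otherwise Theorem \ref{BB} applies.

Suppose that a member of $Z$ has a ghost. The moduli spaces of pointed stable curves are connected, so we can deform the contracted part until it has an elliptic tail. Thus $Z$ meets the image of
\[
\Mb_{g-1,1}(X,e)\times\Mb_{1,1}\to\Mb_{g,0}(X,e).
\]
This image is connected by induction, and it meets $\Lambda$.

Suppose instead that a member of $Z$ has a leaf and no ghost. Let $e_2$ be the degree of the leaf, and put $e_1=e-e_2\geqslant1$. By induction,
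\[
M_1=\Mb_{g,1}(X,e_1)\quad\text{and}\quad M_2=\Mb_{0,1}(X,e_2)
\]
are connected. Our map is the image of a point $(f_1,f_2)$ under the gluing morphism $M_1\times_XM_2\to\Mb_{g,0}(X,e)$. By Lemma \ref{dominant}, $f_2$ lies in a closed subvariety $W\subset M_2$ that surjects onto $X$.

Let $\CU\to X$ be the universal family over an irreducible component of the space of lines. It is also surjective. Define $X$-morphisms $s_i:\CU\to M_i$ as follows. Given a line $L$ and $x\in L$, take a fixed pointed curve of the appropriate genus, contract it to $x$, attach $e_i$ copies of $L$ at $x$, and stabilize.

We now move $(f_1,f_2)$ inside $M_1\times_XM_2$. Lemma \ref{drag}(1), applied to $M_1\times_XW$, connects it to a point $(s_1(u),f_2')$. The same lemma, applied to $\CU\times_XM_2$, connects this to a point $(s_1(u_1),s_2(u_2))$. By Lemma \ref{drag}(2), we can move further until $u_1=u_2$. The resulting stable map lies in $\Lambda$.
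\end{proof}

\subsection{Fano threefolds of arbitrary index}\label{anyindex}\hfill

\smallskip\noindent
Now let $X$ be a smooth Fano threefold with $-K_X$ very ample. We use three known results.
\begin{enumerate}
\item[(a)] For $g\geqslant2$, a complete subvariety of $M_g$ has dimension at most $g-2$ \cite{Dia84}.
\item[(b)] A map from a smooth genus $g$ curve to a K3 surface, birational onto its image, deforms in a family of dimension at least $g$; see \cite[Section 2]{CGL22}.
\item[(c)] A surjective morphism from a normal projective variety to a K3 surface has no non-trivial deformations with fixed source and target \cite[Theorem 1.2]{HKP06}.
\end{enumerate}
We also use the following form of the rigidity lemma. Let $C$ be a smooth projective curve and $T$ a projective variety. If $\Phi:C\times T\to Y$ induces a generically finite map $T\to\Mor(C,Y)$, then each $\Phi_c:T\to Y$ is generically finite. Indeed, a curve in $T$ contracted by one $\Phi_c$ is contracted by all of them.

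\begin{prop}\label{break}
Let $g\geqslant1$. No connected component $Z$ of $\Mb_{g,0}(X,\beta)$ consists entirely of maps that have smooth domain and are birational onto their images.
\end{prop}

\begin{proof}
Suppose that $Z$ does. Fix a Lefschetz pencil in $|-K_X|$, with smooth base curve $\Gamma$. Each member is a K3 surface with at most one node.

\smallskip\noindent\textbf{Case 1. Some map in $Z$ has image in a member $S$ of the pencil.}
Let $\widetilde S$ be the minimal resolution, and let $R$ be its exceptional curve, if there is one. Among the maps in $Z$ with image in $S$, choose one whose lift to $\widetilde S$ has maximal intersection number with $R$. By (b), this lift lies in an irreducible component $N$ of the Kontsevich space of $\widetilde S$ with $\dim N\geqslant g$.

Every member of $N$ pushes forward to $Z$. It therefore consists of a smooth genus $g$ curve together with rational trees mapping into $R$. Since $R^2<0$, such trees would contradict maximality. So all domains are smooth.

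If $g\geqslant2$, then by (a) the fibres of $N\to M_g$ have dimension at least two. After a base change we obtain $\Phi:C\times T\to\widetilde S$, where $T$ is a smooth projective surface that is generically finite over its image in $N$. Each $\Phi_c$ is surjective. By (c), $\Phi_c$ does not depend on $c$, so the maps in the family are constant. This is absurd.

If $g=1$, the $j$-invariant is constant on $N$. A complete curve in $N$ gives, after a base change, a surjective morphism $C\times T\to\widetilde S$. By (c), it is invariant under the translations of $C$. This is again absurd.

\smallskip\noindent\textbf{Case 2. No map in $Z$ has image in a member of the pencil.}
Let $\pi:\widetilde X\to\BP^1$ be the fibration on the blow-up of $\Gamma$, and let $F$ be a fibre. Then $-K_{\widetilde X}=F$ and $K_{\widetilde X/\BP^1}=F$. Choose a member of $Z$ whose lift to $\widetilde X$ has minimal degree $k$ over $\BP^1$. We have $k\geqslant2$, since $g\geqslant1$. Let $N$ be an irreducible component of the Kontsevich space of $\widetilde X$ through this lift. Then $\dim N\geqslant k$.

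The curves contracted by $\widetilde X\to X$ have positive degree over $\BP^1$. As in Case 1, minimality shows that all members of $N$ have smooth domain. Taking branch divisors defines a morphism
\[
N\to|\CO_{\BP^1}(b)|,\qquad b=2g-2+2k.
\]
The branch divisor of a smooth cover of degree $k$ has no point of multiplicity $k$ or more. The divisors with such a point form a closed subvariety of codimension $k-1$. The image of $N$ is complete and misses this subvariety, so it has dimension at most $k-2$.

The fibres of the branch morphism thus have dimension at least two. Only finitely many covers have a given branch divisor. After a base change we obtain a fixed cover $C\to\BP^1$ and a $\BP^1$-morphism $\Phi:C\times T\to\widetilde X$, where $T$ is a smooth projective surface that is generically finite over its image in $N$. Each $\Phi_c$ is generically finite onto a fibre of $\pi$. In particular, the preimage of the critical points of $\pi$ has codimension at least two.

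For general $t\in T$, the Jacobian of the $\Phi_c$ at $t$ therefore gives a non-zero map
\[
\Phi^*\omega_{\widetilde X/\BP^1}|_{C\times\{t\}}\to\CO_C.
\]
Its source has degree $k>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cycles}]
Addition of cycles is continuous, so it suffices to treat an integral curve $C$. We use induction, first on the degree and then on the geometric genus $g$. If $g\geqslant1$, apply Proposition \ref{break} to the component containing the normalization of $C$. It deforms $C$ to a cycle that is either non-integral or integral of smaller geometric genus. If $g=0$ and $-K_X\cdot C>4$, Mori's Bend-and-Break \cite[II.5]{Kol96} deforms $C$ to a non-integral cycle. In each case the induction hypothesis applies to the components of the new cycle.
\end{proof}

\begin{thebibliography}{BLRT22}

\bibitem[AK10]{AK10} V. Alexeev and A. Knutson, \emph{Complete moduli spaces of branchvarieties}, J. Reine Angew. Math. 639 (2010); arXiv:math/0602626.

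\bibitem[BLRT22]{BLRT22} R. Beheshti, B. Lehmann, E. Riedl, and S. Tanimoto, \emph{Moduli spaces of rational curves on Fano threefolds}, Adv. Math. 408 (2022).

\bibitem[CGL22]{CGL22} X. Chen, F. Gounelas, and C. Liedtke, \emph{Curves on K3 surfaces}, Duke Math. J. 171 (2022).

\bibitem[CH98]{CH98} L. Caporaso and J. Harris, \emph{Counting plane curves of any genus}, Invent. Math. 131 (1998).

\bibitem[CS09]{CS09} I. Coskun and J. Starr, \emph{Rational curves on smooth cubic hypersurfaces}, Int. Math. Res. Not. (2009).

\bibitem[Dia84]{Dia84} S. Diaz, \emph{A bound on the dimensions of complete subvarieties of $\mathcal M_g$}, Duke Math. J. 51 (1984).

\bibitem[EGA]{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES 28 (1966).

\bibitem[Fen25]{Fen25} E. Feng, \emph{Moduli space of genus one curves on cubic threefold}, arXiv preprint, 2025.

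\bibitem[FO26]{FO26} E. Feng and F. Okamura, \emph{Moduli space of genus one curves on quartic and quintic del Pezzo threefolds}, arXiv:2606.00876.

\bibitem[Har62]{Har62} R. Hartshorne, \emph{Complete intersections and connectedness}, Amer. J. Math. 84 (1962).

\bibitem[Has24]{Has24} M. Hase-Liu, \emph{A higher genus circle method and an application to geometric Manin's conjecture}, arXiv preprint, 2024.

\bibitem[HKP06]{HKP06} J.-M. Hwang, S. Kebekus, and T. Peternell, \emph{Holomorphic maps onto varieties of non-negative Kodaira dimension}, J. Algebraic Geom. 15 (2006).

\bibitem[IP99]{IP99} V. Iskovskikh and Yu. Prokhorov, \emph{Fano varieties}, Encyclopaedia Math. Sci. 47, Springer, 1999.

\bibitem[JLR26]{JLR26} E. Jovinelly, B. Lehmann, and E. Riedl, \emph{Finding large families of rational curves through Bend-and-Break}, arXiv:2608.27696.

\bibitem[Kol96]{Kol96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

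\bibitem[KP01]{KP01} B. Kim and R. Pandharipande, \emph{The connectedness of the moduli space of maps to homogeneous spaces}, in Symplectic geometry and mirror symmetry, World Scientific, 2001.

\bibitem[KT23]{KT23} J. Koll\'ar and Z. Tian, \emph{Stable maps of curves and algebraic equivalence of 1-cycles}, arXiv:2302.07069.

\bibitem[LRT25]{LRT25} B. Lehmann, E. Riedl, and S. Tanimoto, \emph{Non-free curves on Fano varieties}, Osaka J. Math. 62 (2025).

\bibitem[LT19]{LT19} B. Lehmann and S. Tanimoto, \emph{Geometric Manin's conjecture and rational curves}, Compos. Math. 155 (2019).

\bibitem[Sta00]{Sta00} J. Starr, \emph{Rational curves on hypersurfaces in $\BP^n$}, Ph.D. thesis, Harvard University, 2000.

\bibitem[TZ14]{TZ14} Z. Tian and H. R. Zong, \emph{One-cycles on rationally connected varieties}, Compos. Math. 150 (2014).

\bibitem[Vak00]{Vak00} R. Vakil, \emph{The enumerative geometry of rational and elliptic curves in projective space}, J. Reine Angew. Math. 529 (2000).

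\end{thebibliography}

\end{document}
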